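\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CSP}{\#\mathrm{CSP}}
\newcommand{\PlCSP}{\mathrm{Pl}\text{-}\#\mathrm{CSP}}
\newcommand{\PlGH}{\mathrm{Pl}\text{-}\mathrm{GH}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}

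\title{Matchgates are universal for planar \#CSP with positive weights\\ on every finite domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a complexity dichotomy for planar \#CSP with positive constraint functions, for every finite domain and all arities. Each such problem is either \#P-hard, or is solved by running Valiant's holographic algorithm independently on Boolean coordinates of the domain. We prove the same for arbitrary complex valued constraint functions, provided that they realize one nonsingular positive matrix. The main tool is a product of constraint functions in a Grassmann algebra, which takes the place of thickening when the arity exceeds two.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $D$ be a set of $q$ colors, and let $\cF$ be a finite set of \emph{constraint functions} $f\colon D^k\to\C$, whose arities $k$ may differ. An instance $\Omega$ of $\CSP(\cF)$ has a set $X$ of variables and a list of constraints, each of which applies some $f\in\cF$ to a tuple of variables. The task is to compute the \emph{partition function}
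\[
Z(\Omega)=\sum_{\xi\colon X\to D}\ \prod_{(f;\,v_1,\dots,v_k)} f\big(\xi(v_1),\dots,\xi(v_k)\big).
\]
If $\cF$ consists of one symmetric matrix $M$, an instance is a graph $G$, and its value $Z_M(G)$ is a weighted count of graph homomorphisms. If all functions in $\cF$ are positive, $Z$ is the partition function of a general spin system with finite energies and many-body interactions.

On unrestricted instances these problems are well understood. Dichotomies between polynomial time and \#P-hardness were proved for graph homomorphisms with $0$-$1$, nonnegative, real and complex weights \cite{DG,BG,GGJT,CCL}, and for \#CSP first without weights \cite{Bul,DR} and eventually with complex weights \cite{CC}.

Planar instances admit more algorithms. The FKT algorithm \cite{TF,Kas} counts planar perfect matchings, and Valiant's holographic algorithms \cite{Val08} use it to solve many problems that are \#P-hard in general. The central question about the planar problem $\PlCSP(\cF)$ is whether this method is \emph{universal}, that is, whether it accounts for everything that planarity makes tractable. For $q=2$ it does, by work of Cai, Lu and Xia \cite{CLX}, Guo and Williams \cite{GW}, and Cai and Fu \cite{CF}.

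For larger domains, the classifications known to us concern the problem $\PlGH(M)$ defined by one real symmetric matrix. Cai and Maran settled $q=3$ \cite{CM23} and the nonnegative full rank case of $q=4$ \cite{CM24}, where tensor products of matchgates first appear. Further classes were treated in \cite{CMY,MCT}. Recently Liu and Meng \cite{LM} and, independently, Cai and Tang \cite{CT} classified all nonnegative symmetric matrices.

We answer the universality question for positive constraint functions, with no restriction on the domain, the arities, the number of functions or their symmetry. Call $\cF$ \emph{layered} if the colors can be named by pairs $(\sigma,z)\in\{\pm1\}^d\times Y$ so that every $f\in\cF$ has the form
\begin{equation}\label{eq:layered}
f\big((\sigma_1,z_1),\dots,(\sigma_k,z_k)\big)=\prod_{a=1}^k u_a(z_a)\ \prod_{j=1}^d h_j(\sigma_{1,j},\dots,\sigma_{k,j}),
\end{equation}
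where the $u_a$ are arbitrary and the Fourier transform of each $h_j$ is a matchgate signature. Layered sets are solved on planar instances by $d$ runs of the FKT algorithm. We prove three converses.
\begin{enumerate}
\item If the functions in $\cF$ are positive, then $\PlCSP(\cF)$ is \#P-hard unless $\cF$ has the same partition function as a layered set on every planar instance (Theorem~\ref{thm:positive}).
\item If the mirror image of each function is also available, then the problem is \#P-hard unless $\cF$ itself is layered. This explicit criterion extends to nonnegative functions with zeros, under a connectivity condition (Theorem~\ref{thm:connected}).
\item If the functions in $\cF$ take arbitrary complex values, and some planar gadget over $\cF$ realizes a nonsingular positive matrix, then the problem is \#P-hard unless $\cF$ is layered with $|Y|=1$. A weaker condition on the matrix suffices (Theorem~\ref{thm:complex}).
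\end{enumerate}
The weaker conclusion in the first statement is forced, as an example at the end of the paper shows. We do not classify all sets of functions with zeros or signs. For instance, a single Hadamard matrix and the bipartite matrices of \cite{LM,CT} fall outside our hypotheses.

The methods for matrices meet three obstacles at higher arity. Thickening, which raises a function to an entrywise power, destroys planarity. Edge gadgets do not detect the failure of the matchgate identities: for $q=2$, functions invariant under exchanging the colors realize only Ising matrices. Finally, gadgets may be unable to tell the $d$ layers apart, so the Boolean theorem cannot be applied to one layer at a time.

We get around these obstacles by writing constraint functions as elements of a Grassmann algebra, a representation familiar for matchgates \cite{Bra}. Once a product of Ising matrices is available, multiplication in this algebra is a planar operation. The logarithms of the available functions then form vector spaces, closed under contraction of indices. From any term of degree above two we obtain, using invariant theory of the orthogonal group, a quartic interaction that counts matchings in nonplanar graphs. For a single layer, this has a counterpart in quantum computing: every pure non-Gaussian fermionic state makes matchgate circuits universal \cite{HJKSY}.

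The Boolean coordinates are found in Section~\ref{sec:cube}. For one matrix, the result of that section is due to \cite{LM,CT}. We need it for a whole set of functions at once, and include a short proof. It uses the maximal logarithmic support and the distance kernels of Liu and Meng, the space of entrywise logarithms of Cai and Tang, and the bridge gadget of \cite{CM24}. A counting argument replaces the entropy argument of \cite{LM} and the classification of distance-regular graphs used in \cite{CT}.

\section{Preliminaries}

\subsection{Model of Computation}

We use the model of \cite[Section~2.1]{CM24}. The values of a finite set of functions generate a field of the form $\mathbb{Q}(X_1,\dots,X_r)(\beta)$, with the $X_i$ algebraically independent and $\beta$ algebraic over $\mathbb{Q}(X_1,\dots,X_r)$. Such a presentation is fixed along with the problem. Arithmetic, the solution of linear systems, and conversion between fixed presentations take polynomial time. Hardness refers to polynomial time Turing reductions. For algebraic weights our theorems are statements in the usual model, although transcendental weights occur in intermediate problems.

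\subsection{Definitions}

A \emph{planar instance} is a plane bipartite multigraph whose nodes are the variables and the constraints. Each constraint has a marked first edge, and reads its arguments counterclockwise from there. Functions have arity at least one. Binary functions are identified with matrices, and $\PlGH(M)$ is $\PlCSP(\{M\})$.

A \emph{gadget} is a planar instance drawn in a disk, with $k$ dangling edges from variables to the boundary. It \emph{realizes} the $k$-ary function obtained by fixing the colors on these edges and summing over all consistent assignments. Replacing a constraint by a gadget that realizes its function preserves planarity and $Z$. For example, gadgets realize $AB$, $A^{\tp}$, the entrywise product $A\circ B$, and the diagonal of $A$ as a unary function. They also sum out an argument, identify two cyclically adjacent arguments, and form the \emph{juxtaposition}
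\[
(f\otimes g)(x_1,\dots,x_{k+l})=f(x_1,\dots,x_k)\,g(x_{k+1},\dots,x_{k+l}).
\]
The \emph{mirror image} of $f$ is the function $f(x_k,\dots,x_1)$. For $k\ge3$ it need not be realizable from $f$.

A function is \emph{positive} if all its values are positive reals. We write $\exp_\circ$, $\log_\circ$, $|A|$ and $A^{\circ t}$ for entrywise operations, and $\exp$, $\log$ and $A^t$ for matrix functions. For a scalar $s>0$ and a matrix $\nu$, the matrix $s^\nu$ has entries $s^{\nu(x,y)}$. The all-ones matrix is $J$.

\subsection{Matchgates and Known Hardness Results}

A \emph{matchgate} is an edge-weighted plane graph with external vertices $1,\dots,k$ in order on its outer face. Its \emph{signature} maps $S\subseteq[k]$ to the total weight of the perfect matchings that remain when the vertices in $S$ are deleted. Let $\hM$ be the set of functions
\[
h(\sigma_1,\dots,\sigma_k)=\sum_{S\subseteq[k]}\widehat h(S)\prod_{a\in S}\sigma_a,\qquad \sigma_a\in\{\pm1\},
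\]
for which $\widehat h$ is a scalar multiple of a matchgate signature. We use the following standard facts \cite{Val08,CG,CF}.

\begin{theorem}\label{thm:matchgates}
\begin{enumerate}
\item[(a)] $\PlCSP(\cF)$ is computable in polynomial time for every finite $\cF\subset\hM$.
\item[(b)] $\hM$ is closed under gadgets, mirror images and limits.
\item[(c)] If $A$ is skew-symmetric and $\widehat h(S)$ is the Pfaffian of its principal submatrix $A_S$, then $h\in\hM$.
\item[(d)] The unary members of $\hM$ are $a$ and $a\sigma$. The binary members are $a+b\sigma\sigma'$ and $a\sigma+b\sigma'$.
\end{enumerate}
\end{theorem}

A function on the domain $\{\pm1\}^d$ is a \emph{matchgate product} if it equals $c\prod_{j=1}^d h_j(\sigma_{1,j},\dots,\sigma_{k,j})$ with $c\in\C$ and $h_j\in\hM$. By (d), a positive unary matchgate product is constant, and a positive binary one is symmetric.

\begin{lemma}\label{lem:tractable}
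If $\cF$ is layered, then $\PlCSP(\cF)$ is computable in polynomial time.
\end{lemma}
\begin{proof}
By \eqref{eq:layered}, the partition function is the product of one sum over $Y$ for each variable and of $d$ planar Boolean partition functions over $\hM$.
\end{proof}

\begin{theorem}\label{thm:hard}
The following problems are \#P-hard.
\begin{enumerate}
\item[(a)] $\PlGH(I+J)$ on a domain of size at least $3$ \cite{Ver}.
\item[(b)] $\PlGH\left(\begin{smallmatrix}a&b\\ b&c\end{smallmatrix}\right)$, where $a,b,c>0$, $ac\ne b^2$ and $a\ne c$ \cite{GW}.
\item[(c)] Counting the matchings, of all sizes, in an arbitrary graph \cite{Val79}.
\end{enumerate}
\end{theorem}

\section{Interpolation and Limits}

\begin{definition}
A set of functions on $D$ is \emph{tame} if $\PlCSP(\cG)$ is not \#P-hard for any finite subset $\cG$.
\end{definition}

By Zorn's lemma, every tame set lies in a maximal one. So if $\PlCSP(\cF)$ is not \#P-hard, we may study $\cF$ inside a maximal tame set. Such sets have strong closure properties.

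\begin{lemma}\label{lem:closure}
A maximal tame set $\cC$ contains the function $g$ in each of the following cases.
\begin{enumerate}
\item[(a)] $g$ is a scalar multiple of a function realized by a gadget over $\cC$.
\item[(b)] Functions $g_1,g_2,\dots$ are realized by gadgets over a fixed finite subset of $\cC$, the $n$-th being constructible in time $n^{O(1)}$, and one of the following holds.
\begin{enumerate}
\item[(i)] $g_n=\sum_i\lambda_i^nh_i$ with all $\lambda_i\neq0$, and $g=\sum_i\varphi(\lambda_i)h_i$, where $\varphi$ is a homomorphism to $\C^\times$ from the group generated by the $\lambda_i$.
\item[(ii)] $g_n=p(n)$ for a polynomial $p$ whose coefficients are functions, and $g=p(c)$ with $c\in\C$.
\end{enumerate}
\item[(c)] There is a real analytic curve $\gamma(t)\in\cC$, defined on an open interval, such that the values of $g$ satisfy every polynomial equation that holds along $\gamma$.
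\end{enumerate}
\end{lemma}
\begin{proof}
By maximality it suffices, for each finite $\cG\subset\cC$, to reduce $\PlCSP(\cG\cup\{g\})$ to the problem defined by some finite subset of $\cC$. This is immediate in case (a). Otherwise, let $K$ be the field generated by the values of $\cG\cup\{g\}$, and consider an instance with $N$ occurrences of $g$. Its value is $P(g)$, where $P$ is a homogeneous polynomial over $K$ of degree $N$ in a fixed number of variables.

In case (i), $P(g_n)=\sum_\mu c_\mu\mu^n$, where $\mu$ ranges over the $N^{O(1)}$ distinct products of $N$ of the $\lambda_i$. A Vandermonde system gives the $c_\mu$, and $P(g)=\sum_\mu c_\mu\varphi(\mu)$. In case (ii), $P(g_n)$ is a polynomial in $n$ of degree $O(N)$, which we interpolate and evaluate at $c$.

In case (c), a polynomial that does not vanish identically on $\gamma$ vanishes at only countably many $t$. Since $K$ is countable, there is a $t_0$ such that every polynomial over $K$ that vanishes at $\gamma(t_0)$ vanishes on all of $\gamma$, and hence at $g$. An oracle for $\PlCSP(\cG\cup\{\gamma(t_0)\})$ gives $P(\gamma(t_0))$. We now find any homogeneous $P'$ of degree $N$ over $K$ with $P'(\gamma(t_0))=P(\gamma(t_0))$. After clearing denominators and comparing coefficients in a fixed presentation of $K(\gamma(t_0))$ over $K$, this is a linear system over $K$ of polynomial size. Then $P(g)=P'(g)$.
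\end{proof}

Case (c) applies when $g$ is a limit of points of $\gamma$. It also applies when $\gamma$ is a polynomial and $g=\gamma(c)$ for a complex number $c$. Applying (b)(i) to parallel copies and to paths gives the usual thickening and stretching arguments.

\begin{corollary}\label{cor:powers}
Let $\cC$ be a maximal tame set, let $A\in\cC$ be unary or binary, and let $t$ be real. Then $\overline A$ and $|A|$ belong to $\cC$. If $A$ is positive, then $A^{\circ t}\in\cC$. If $A$ is a real positive definite matrix, then $A^t\in\cC$.
\end{corollary}

\section{Reduction to the Boolean Cube}\label{sec:cube}

Throughout Sections~\ref{sec:cube}--\ref{sec:nonmatchgate}, $\cC$ is a maximal tame set containing a matrix that is both positive and positive definite.

Let $\cL$ be the set of real matrices $B$ with $\exp_\circ B\in\cC$. By Corollary~\ref{cor:powers}, $\cL$ is a real vector space. In particular it is closed under limits. Let $\cL_0$ be the subspace of symmetric matrices with zero diagonal. For $B\in\cL$, the matrix with entries $\frac12\big(B(x,y)+B(y,x)-B(x,x)-B(y,y)\big)$ lies in $\cL_0$.

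\begin{lemma}\label{lem:distance}
Let $M\in\cC$ be positive and positive definite. Let $\Gamma$ be the graph on $D$ that joins $x\ne y$ when $(\log M)(x,y)\ne0$. Then $\Gamma$ is connected, and its distance matrix belongs to $\cL$.
\end{lemma}
\begin{proof}
If $\Gamma$ were disconnected, $M=\exp(\log M)$ would have a zero entry.

Suppose that a real matrix $H(t)$ is analytic near $0$, has no identically zero entry, and lies in $\cC$ for small $t>0$. As $t\to0^+$, the matrix $\log_\circ|H(t)|/\log t$ tends to the matrix of orders of vanishing of the entries of $H$ at $0$. So that matrix lies in $\cL$.

Apply this to $H(t)=M^t$, whose entries are nonzero at $t=1$. The matrix $\nu$ of orders is $0$ on the diagonal, $1$ on the edges of $\Gamma$, and at least $2$ elsewhere. Thus $s^\nu=I+sA+O(s^2)$, where $A$ is the adjacency matrix of $\Gamma$. For small $s>0$ this is a positive definite member of $\cC$, so $(s^\nu)^{t/s}\in\cC$. Letting $s\to0$ gives $\exp(tA)\in\cC$. The orders of vanishing of the entries of $\exp(tA)$ are the distances in $\Gamma$.
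\end{proof}

Among the connected graphs on $D$ whose distance matrix lies in $\cL$, fix a graph $\Gamma$ with the most edges. Let $\delta$ be its distance matrix, so that $s^\delta\in\cC$ for all $s>0$. Let $\Int(x,y)$ be the set of vertices on shortest paths from $x$ to $y$.

\begin{lemma}\label{lem:additive}
Let $\delta(x,y)=n$. Then exactly $n$ neighbors of $y$ are closer to $x$ than $y$ is. For every $B\in\cL_0$, the entry $B(x,y)$ is the sum of $B$ over the edges of any shortest path from $x$ to $y$.
\end{lemma}
\begin{proof}
The positive matrix $N(s)=s^\delta\circ\exp_\circ B$ belongs to $\cC$. It equals $I+sA_B+O(s^2)$, where $A_B$ agrees with $\exp_\circ B$ on the edges of $\Gamma$ and is zero elsewhere. For small $s>0$ it is positive definite, and $\log N(s)=sA_B+O(s^2)$ is nonzero on every edge of $\Gamma$. By Lemma~\ref{lem:distance} and the choice of $\Gamma$, it has no other nonzero entry off the diagonal.

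Now compare the coefficients of $s^n$ in entry $(x,y)$ of $N(s)=\exp(\log N(s))$. This gives
\[
n!\,e^{B(x,y)}=\sum_{\pi}e^{B(\pi)},
\]
where $\pi$ ranges over the shortest paths from $x$ to $y$, and $B(\pi)$ is the sum of $B$ along $\pi$. Taking $B=0$ shows that there are $n!$ such paths, which implies the first assertion. The identity also holds for all real multiples of $B$, and this forces $B(\pi)=B(x,y)$ for every $\pi$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $vw$ be an edge of $\Gamma$, and suppose that $\delta(x,v)=\delta(x,w)$.
\begin{enumerate}
\item[(a)] No set $\Int(x,y)$ contains both $v$ and $w$.
\item[(b)] Some common neighbor of $v$ and $w$ is closer to $x$ than they are.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $s,t>0$, the bridge gadget with one parallel edge realizes the matrix with entries
\[
s^{-2\delta(x,y)}\sum_{u,u'}s^{\delta(x,u)+\delta(u,y)+\delta(x,u')+\delta(u',y)}\,t^{\delta(u,u')}.
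\]
Its limit as $s\to0$ is $\sum_{u,u'\in\Int(x,y)}t^{\delta(u,u')}$. The limit is positive and symmetric, and equals $1$ on the diagonal and $2+2t$ on edges. By Lemma~\ref{lem:additive} it equals $(2+2t)^n$, where $n=\delta(x,y)$. So $\Int(x,y)$ has $2^n$ vertices and $n2^n$ ordered pairs of adjacent vertices. Each $u\in\Int(x,y)$ has $\delta(x,u)$ neighbors closer to $x$ and $\delta(u,y)$ neighbors closer to $y$, all in $\Int(x,y)$. These already account for $n2^n$ pairs, so no edge in $\Int(x,y)$ has both ends at the same distance from $x$.

(b) For $B\in\cL_0$, take the entrywise logarithm of the product $s^\delta\,(t^\delta\circ\exp_\circ B)$ and differentiate at $t=0$. This shows that the matrix with entries
\begin{equation}\label{eq:neighbors}
\sum_{u\sim y}s^{\delta(x,u)-\delta(x,y)}\,e^{B(u,y)}
\end{equation}
lies in $\cL$ for all $s>0$. Hence so does the coefficient of each power of $s$.

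Let $\alpha(x,y)$ be the number of neighbors $u$ of $y$ with $\delta(x,u)=\delta(x,y)$. The coefficient of $s^0$ for $B=0$ shows that $\alpha\in\cL$. Put $\lambda=\frac12(\alpha+\alpha^{\tp})\in\cL_0$. On an edge, $\lambda$ is the number of triangles containing that edge. Next take $B=c\lambda$ in \eqref{eq:neighbors}, extract the coefficient of $s^{-1}$, and differentiate at $c=0$. We find that
\[
\beta(x,y)=\sum_{u\sim y,\ \delta(x,u)<\delta(x,y)}\lambda(u,y)
\]
defines a member of $\cL$. It vanishes on the diagonal and agrees with $\lambda$ on edges. So $\beta+\beta^{\tp}=\alpha+\alpha^{\tp}$ by Lemma~\ref{lem:additive}.

The number $\beta(x,y)$ counts pairs $(u,u')$ such that $u,u',y$ form a triangle and $u$ is closer to $x$ than $y$ is. By (a), $\delta(x,u')=\delta(x,y)$ for each such pair. Moreover $u'$ determines $u$. Indeed, two choices $u_1,u_2$ would be nonadjacent by (a), and then the edge $yu'$ in $\Int(u_1,u_2)$ would violate (a). Thus $\beta\le\alpha$ entrywise, and therefore $\beta=\alpha$. So every neighbor counted by $\alpha(x,v)$ occurs in such a pair, which is (b).
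\end{proof}

The next lemma is a variant of Mulder's characterization of Hamming graphs \cite{Mul}.

\begin{lemma}\label{lem:hamming}
$\Gamma$ is a Cartesian product of complete graphs.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}(a), the common neighbors of the ends of an edge are pairwise adjacent. So each edge lies in a unique maximal clique. By Lemma~\ref{lem:local}(b), each maximal clique then has a unique vertex nearest to any given vertex.

Let $o$ be a vertex of minimum degree, and call $\delta(o,x)$ the \emph{level} of $x$. Let $C_1,\dots,C_d$ be the maximal cliques containing $o$, and let $H$ be their Cartesian product. Define $\pi\colon D\to H$ by letting $\pi_i(x)$ be the vertex of $C_i$ nearest to $x$. The coordinates of $\pi(x)$ that differ from $o$ are the neighbors of $o$ that are closer to $x$. By Lemma~\ref{lem:additive}, their number is the level of $x$.

We first show that $\pi$ maps each edge $xy$ to an edge. If $y$ is one level above $x$, every neighbor of $o$ that is closer to $x$ is also closer to $y$. So $\pi(y)$ arises from $\pi(x)$ by changing one coordinate equal to $o$. If $x$ and $y$ both have level $n$, take a common neighbor $w$ of level $n-1$. Then $\pi(x)$ arises from $\pi(w)$ by changing some coordinate $i$ from $o$ to $u$, and $\pi(y)$ by changing some coordinate $j$ from $o$ to $v$. If $i\ne j$, then $\delta(x,u)=n-1$ and $\delta(y,u)=n+1$, which is impossible. If $u=v$, the edge $xy$ lies in $\Int(u,w)$ and violates Lemma~\ref{lem:local}(a). So $i=j$ and $u\ne v$, as required.

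Next, $\pi$ is injective, by induction on the level. This is clear up to level $1$. Suppose that distinct $x,x'$ of level $n\ge2$ have the same image, so that they are nonadjacent. The $n$ lower neighbors of each are mapped onto the $n$ lower neighbors of $\pi(x)$. So $x$ and $x'$ have the same lower neighbors. Two vertices at distance two have exactly two common neighbors, and so $n=2$. But then the two lower neighbors lie in different cliques $C_i$ and have the three common neighbors $o,x,x'$, a contradiction.

Finally, $H$ is regular of degree $\deg(o)$. By the choice of $o$, the map $\pi$ sends the neighbors of each $x$ onto those of $\pi(x)$. As $H$ is connected, $\pi$ is an isomorphism.
\end{proof}

\begin{theorem}\label{thm:cube}
The domain can be identified with $\{\pm1\}^d$ so that the following hold.
\begin{enumerate}
\item[(a)] The matrix $K_w(\sigma,\sigma')=\prod_{j=1}^d(1+w\sigma_j\sigma'_j)$ belongs to $\cC$ for every $w\in\C$.
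\item[(b)] Every positive unary function in $\cC$ is constant.
\item[(c)] If $A\in\cC$ is positive and symmetric, then $\log_\circ A$ is a linear combination of $1$ and the functions $\sigma_j\sigma'_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $D=C_1\times\dots\times C_d$ as in Lemma~\ref{lem:hamming}, with $m_j=|C_j|\ge2$. Suppose that a matrix
\begin{equation}\label{eq:coordinates}
B(x,y)=\sum_j\beta_j\,\mathbf 1[x_j\ne y_j]
\end{equation}
lies in $\cL$, and let $S$ be the set of $j$ at which $\beta_j$ attains its maximum $\beta$. Letting $t\to\infty$ in $2^{-\delta}\circ\exp_\circ(t(B-\beta\delta))$ shows that $\cC$ contains
\[
W_S=\bigotimes_{j\in S}(I+J)\ \otimes\ \bigotimes_{j\notin S}I .
\]

The matrix $\lambda$ from the proof of Lemma~\ref{lem:local} has the form \eqref{eq:coordinates} with $\beta_j=m_j-2$. For the corresponding $S$ and a connected graph $G$, we have $Z_{W_S}(G)=Z_{I+J}(G)^{|S|}\prod_{j\notin S}m_j$, where $I+J$ has order $\max_jm_j$. Since $Z_{I+J}(G)$ is a positive integer, we can recover it. Theorem~\ref{thm:hard}(a) and tameness therefore give $m_j=2$ for all $j$. For now, name the colors by $\{0,1\}^d$.

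Apply Lemma~\ref{lem:additive} to both diagonals of a square in this cube. It follows that each $B\in\cL_0$ takes equal values on opposite edges, and hence has the form \eqref{eq:coordinates}.

Let $u\in\cC$ be positive and unary. As $s\to0$, the matrix $s^{-\delta}\circ(s^\delta\operatorname{diag}(u)s^\delta)$ tends to $\sum_{v\in\Int(x,y)}u(v)$. So
\[
B(x,y)=\log\frac{\sum_{v\in\Int(x,y)}u(v)}{\sqrt{u(x)u(y)}}
\]
lies in $\cL_0$. The two diagonals $xy$ and $x'y'$ of a square have the same value of $B$ and the same set $\Int$. Thus $u(x)u(y)=u(x')u(y')$, and so $u(x)=c\prod_j\rho_j^{x_j}$.

Suppose that $u$ is not constant. After flipping coordinates and replacing $u$ by a power and a multiple, we may assume that $c=1$, that all $\rho_j\ge1$, and that $\max_j\rho_j=2$. Here $\beta_j=\log(\rho_j^{1/2}+\rho_j^{-1/2})$, so $S=\{j:\rho_j=2\}$. Then $\cC$ contains
\[
\operatorname{diag}(u)\,W_S\operatorname{diag}(u)=\bigotimes_{j\in S}\begin{pmatrix}2&2\\2&8\end{pmatrix}\otimes\bigotimes_{j\notin S}\begin{pmatrix}1&0\\0&\rho_j^2\end{pmatrix}.
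\]
On a connected graph with $m$ edges, each diagonal factor contributes the known number $1+\rho_j^{2m}$. Dividing by these and taking a root solves a problem from Theorem~\ref{thm:hard}(b). This contradiction proves (b).

Now rename the colors by $\{\pm1\}^d$. By (b), a positive symmetric $A\in\cC$ has constant diagonal. So $\log_\circ A$ is a constant plus a matrix \eqref{eq:coordinates}, which proves (c). For $-1<w<1$, the matrix $K_w$ is a multiple of $s^\delta$ with $s=(1-w)/(1+w)$. Lemma~\ref{lem:closure}(c) extends this to (a).
\end{proof}

\begin{corollary}\label{cor:firstorder}
Suppose that $g_c=1+ch+O(c^2)$ belongs to $\cC$ for all small complex $c$. If $g_c$ is unary, then $h$ is constant. If $g_c$ is a symmetric matrix, then $h$ is a linear combination of $1$ and the $\sigma_j\sigma'_j$.
\end{corollary}
\begin{proof}
We have $|g_c|\in\cC$ and $\log_\circ|g_c|=\operatorname{Re}(ch)+O(|c|^2)$. Apply Theorem~\ref{thm:cube}, and let $c$ tend to $0$ along the real and the imaginary axis.
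\end{proof}

\section{Grassmann Products of Constraint Functions}

We keep the coordinates of Theorem~\ref{thm:cube}, and assume $d\ge1$. Let $\Lambda_k$ be the Grassmann algebra over $\C$ with anticommuting generators $\theta_1,\dots,\theta_k$. For $S\subseteq[k]$, let $\theta_S$ be the product of the $\theta_a$, $a\in S$, in increasing order. We identify the $k$-ary functions with the elements of $\cA_k=\Lambda_k^{\otimes d}$ through
\[
\prod_{j=1}^d\prod_{a\in S_j}\sigma_{a,j}\ \longleftrightarrow\ \theta_{S_1}\otimes\dots\otimes\theta_{S_d}.
\]
The tensor product is the ordinary one, so different factors commute. The constant term of $f$ is its average value. In this section and the next, products, $\exp$ and $\log$ of elements of $\cA_k$ are taken in this algebra.

A monomial has \emph{parity} $(|S_1|,\dots,|S_d|)\in\mathbb Z_2^d$, and we write $f=\sum_\epsilon f_\epsilon$ for the decomposition by parity. We call $f$ \emph{even} if $f=f_0$. Even elements are central. Let $\theta_{a,j}$ denote $\theta_a$ in factor $j$, and $\partial_{a,j}$ the left derivative with respect to it. Put
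\[
\Delta_{ab}=\sum_{j=1}^d\partial_{b,j}\,\partial_{a,j}.
\]
These operators commute with one another.

\begin{lemma}\label{lem:operations}
Each of the following operations is performed by a gadget whose other constraints belong to $\cC$. In particular, $\cC$ is closed under them.
\begin{enumerate}
\item[(a)] Any substitution $\theta_a\mapsto\sum_{b=1}^lL_{ab}\theta_b$, applied in all $d$ factors.
\item[(b)] Multiplication in $\cA_k$.
\item[(c)] The operator $\exp(c\Delta_{ab})$, for $c\in\C$.
\item[(d)] The map $f\mapsto f_0$.
\end{enumerate}
Moreover, let $n$ functions from a fixed finite subset of $\cC$ each be placed on some tuple of the $k$ variables. Then a gadget for their product in $\cA_k$, over a fixed finite subset of $\cC$, can be constructed in time polynomial in $n+k$.
\end{lemma}
\begin{proof}
Applying the matrix $2^{-d}K_w$ to argument $a$ substitutes $w\theta_a$ for $\theta_a$. Averaging over an argument sets its generator to zero, and we can also insert an unused argument.

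Now join two adjacent arguments $a$ and $b=a+1$ by the constraint $K_w$. Pointwise multiplication by $\sigma_a\sigma_b$ exchanges $1$ with $\theta_a\theta_b$, and $\theta_a$ with $\theta_b$. So in each factor the new constraint acts as
\[
1+w\,(\theta_a\theta_b+\theta_b\partial_a+\theta_a\partial_b+\partial_b\partial_a).
\]
Conjugating by the scalings $\theta_a\mapsto\alpha\theta_a$ and $\theta_b\mapsto\beta\theta_b$ multiplies the four terms by $\alpha\beta$, $\beta/\alpha$, $\alpha/\beta$ and $1/(\alpha\beta)$. Choose $\alpha,\beta\in\{t,t^{-1}\}$ and $w=ct^2$, and let $t\to0$. By Lemma~\ref{lem:closure}(c), for each of the four terms $X$, the set $\cC$ contains a function of arity four that acts on adjacent arguments as $(1+cX)^{\otimes d}$.

The operator $1+c\theta_b\partial_a$ is the substitution $\theta_a\mapsto\theta_a+c\theta_b$, and similarly with $a$ and $b$ exchanged. These substitutions, together with scalings, insertions and deletions, generate all linear substitutions. This proves (a). In particular, we can permute the generators. Then $(1+c\partial_b\partial_a)^{\otimes d}=\exp(c\Delta_{ab})$ gives (c).

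The juxtaposition of $f$ and $g$ is their product on disjoint sets of generators. Substituting $\theta_{k+a}\mapsto\theta_a$ gives (b). For the last assertion, juxtapose the $n$ functions, sort their generators by adjacent transpositions, and merge adjacent generators that name the same variable. Only finitely many different operations are used.

For (d), juxtapose $f$ with $K_1=(1+\theta_{k+1}\theta_{k+2})^{\otimes d}$. By (a), move generator $k+1$ to the front, and call it $\theta_0$. In each factor, $\theta_S$ becomes
\[
\theta_S+(-1)^{|S|}\,\theta_0\,\theta_S\,\theta_{k+2}.
\]
The first and last arguments are cyclically adjacent, so we may identify them and average. This turns the expression into $(1+(-1)^{|S|})\theta_S$, and $f$ into $2^df_0$.
\end{proof}

\begin{remark}
For one layer, the constructions in (a) and (c) use only gadgets, limits and the functions $1+w\sigma\sigma'$. By Theorem~\ref{thm:matchgates} they preserve $\hM$. Hence for $d$ layers they preserve matchgate products.
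\end{remark}

The even elements of $\cA_k$ form a commutative algebra. We regard it as a subalgebra of the Grassmann algebra $\Lambda(\C^k\otimes\C^d)$, in which all $kd$ generators $\theta_{a,j}$ anticommute, by writing the factors in the order $j=1,\dots,d$. This respects products, substitutions and the operators $\Delta_{ab}$. The group $O_d(\C)$ acts on the index $j$. The even elements are exactly those fixed by the \emph{sign matrices}, the diagonal matrices with entries $\pm1$.

A \emph{diagram} of tensors over $\C^d$ is a multigraph, not necessarily planar, with a tensor at each vertex. Each edge contracts two indices, and any remaining indices are free. The diagram is \emph{closed} if it has no free index.

Over $\C$, a nonzero tensor can have value zero in every closed diagram. The next lemma shows that invariance under sign matrices prevents this. Its proof is the convexity argument of Kempf and Ness \cite{KN}, which Regts \cite{Reg} has also applied to partition functions.

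\begin{lemma}\label{lem:nonvanishing}
\begin{enumerate}
\item[(a)] If $0\ne T\in(\C^d)^{\otimes m}$ is fixed by all sign matrices, then some connected closed diagram of copies of $T$ has nonzero value.
\item[(b)] If $0\ne\Phi\in\cA_k$ is even, then $\exp(\sum_{a<b}c_{ab}\Delta_{ab})\,\Phi^{\otimes n}$ has nonzero constant term for some $n\ge1$ and some numbers $c_{ab}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be $T$ or $\Phi$, and let $W$ be $(\C^d)^{\otimes m}$ or $\Lambda(\C^k\otimes\C^d)$ accordingly, with its standard Hermitian inner product. Every $g\in O_d(\C)$ is $g_0\exp(iX)$, with $g_0$ real orthogonal and $X$ real skew-symmetric. The Lie algebra element $iX$ acts on $W$ by a Hermitian operator $H$. Averaging $X$ over conjugation by sign matrices gives $0$, and these matrices fix $v$. Hence $\langle v,Hv\rangle=0$, and
\[
\|gv\|^2=\langle v,\exp(2H)v\rangle\ \ge\ \langle v,(1+2H)v\rangle=\|v\|^2 .
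\]
So $0$ is not in the closure of the orbit of $v$. (The Zariski and Euclidean closures of an orbit coincide.) For a reductive group, invariant polynomials separate disjoint closed invariant sets \cite[Corollary~1.2]{MFK}. So some homogeneous invariant of degree $n\ge1$ is nonzero at $v$. Equivalently, some invariant linear functional on $W^{\otimes n}$ is nonzero at $v^{\otimes n}$.

By the first fundamental theorem for $O_d(\C)$ \cite[Section~5.3]{GoWa}, the invariant functionals on a tensor power of $\C^d$ are spanned by the complete contractions. This gives a closed diagram of nonzero value, and any of its components proves (a).

For (b), multiplication identifies $W^{\otimes n}$ with $\Lambda(\C^{kn}\otimes\C^d)$. Its part of degree $r$ is the antisymmetrization of $(\C^{kn})^{\otimes r}\otimes(\C^d)^{\otimes r}$. By the same theorem, its invariant functionals are spanned by those that apply a product of operators $\Delta_{ab}$ and take the constant term. Up to factorials, their values at $\Phi^{\otimes n}$ are the coefficients of the constant term in (b), viewed as a polynomial in the $c_{ab}$. So this polynomial is nonzero.
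\end{proof}

\section{Hardness for non-Matchgate Functions}\label{sec:nonmatchgate}

Let $\cV_k$ be the set of even $V\in\cA_k$ with constant term zero such that $\exp(cV)\in\cC$ for all $c\in\C$.

\begin{lemma}\label{lem:logarithms}
\begin{enumerate}
\item[(a)] If $f\in\cC$ is even and has constant term $1$, then $\log f\in\cV_k$.
\item[(b)] $\cV_k$ is a vector space, and linear substitutions map it into $\cV_l$. It contains the homogeneous components of its members with respect to the degree in each of $\theta_1,\dots,\theta_k$.
\item[(c)] If $V\in\cV_k$ and $a\ne b$, then $\Delta_{ab}V$ and $\sum_j(\partial_{a,j}V)(\partial_{b,j}V)$ belong to $\cV_k$ once their constant terms are removed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The power $f^n=\exp(n\log f)$ is a polynomial in $n$, because $\log f$ is nilpotent. Apply Lemmas~\ref{lem:operations} and~\ref{lem:closure}(b)(ii).

(b) Even elements commute, so $\exp(c(V+V'))=\exp(cV)\exp(cV')$. Substitutions are algebra homomorphisms. Scaling the generators and taking linear combinations isolates the homogeneous components.

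(c) For small $c$, the function $\exp(c\Delta_{ab})\exp(V)\in\cC$ is even and has nonzero constant term. Normalize this term to $1$, apply (a), and differentiate the logarithm at $c=0$. Up to a constant, the result is
\[
\exp(-V)\,\Delta_{ab}\exp(V)=\Delta_{ab}V-\sum_j(\partial_{a,j}V)(\partial_{b,j}V).
\]
Replacing $V$ by its multiples separates the two terms.
\end{proof}

For $T\in(\C^d)^{\otimes m}$, put
\[
V_T=\sum_{j_1,\dots,j_m}T_{j_1\dots j_m}\,\theta_{1,j_1}\cdots\theta_{m,j_m},
\]
and let $\cT_m$ be the vector space of all $T$ with $V_T\in\cV_m$. Its members are fixed by sign matrices. So $\cT_m=0$ for odd $m$, and $\cT_2$ consists of diagonal matrices.

\begin{lemma}\label{lem:diagrams}
\begin{enumerate}
\item[(a)] A connected diagram of tensors from the spaces $\cT_l$, with $m\ge1$ free indices in any order, defines a member of $\cT_m$.
\item[(b)] If $\cV_k$ has a nonzero homogeneous element of total degree $m$, then $\cT_m\ne0$.
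\end{enumerate}
\end{lemma}
\begin{proof}
(a) Permuting the generators in $V_T$ permutes the indices of $T$, up to one overall sign. Likewise $\Delta_{ab}V_T$ contracts two indices of $T$, up to an overall sign. If $V=V_T+V_{T'}$ on disjoint sets of generators, with $a$ in the first set and $b$ in the second, then $\sum_j(\partial_{a,j}V)(\partial_{b,j}V)$ contracts an index of $T$ with an index of $T'$, again up to sign. So by Lemma~\ref{lem:logarithms} we may contract first the edges of a spanning tree, and then the remaining edges.

(b) Let $\theta_{a_1,j_1}\cdots\theta_{a_m,j_m}$ have nonzero coefficient in such an element. Substitute $\theta_a\mapsto\sum_{b:\,a_b=a}\theta_b$, and take the component of degree one in each of the $m$ new generators. It has the form $V_T$, and $T_{j_1\dots j_m}$ is the coefficient we started with.
\end{proof}

\begin{lemma}\label{lem:symmetric}
For $m\ge4$, every tensor in $\cT_m$ is symmetric.
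\end{lemma}
\begin{proof}
Otherwise $\cT_m$ contains a nonzero tensor $T$ that is antisymmetric in its first two indices. Take a connected closed diagram of copies of $T$ with nonzero value, and choose a vertex. Its first two indices lie on different edges, since their contraction with each other is zero. Cut these two edges. We obtain a tensor $R_{ijkl}$, where $i,j$ are the ends at the chosen vertex, and $\sum_{i,j}R_{ijij}\ne0$.

The cut diagram is connected. Indeed, all degrees are even, so each component has an even number of free indices. If the diagram were disconnected, the component of the chosen vertex would have just the free indices $i,j$. It would define an antisymmetric member of $\cT_2$, which is zero. Thus $R\in\cT_4$.

Merging the first two generators and the last two shows that
\[
V=\sum_{i,j,k,l}R_{ijkl}\,\theta_{1,i}\theta_{1,j}\theta_{2,k}\theta_{2,l}\in\cV_2 .
\]
Since $R$ is antisymmetric in $i,j$, the coefficients of the monomials $\theta_{1,i}\theta_{1,j}\theta_{2,i}\theta_{2,j}$ with $i<j$ add up to $2\sum_{i,j}R_{ijij}$. So $V\ne0$. As a function, $V$ is a combination of the products $\sigma_i\sigma_i'\sigma_j\sigma_j'$ with $i<j$. The binary functions $\exp(cV)\in\cC$ are even, and hence symmetric. This contradicts Corollary~\ref{cor:firstorder}.
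\end{proof}

\begin{lemma}\label{lem:noquartic}
$\cT_m=0$ for all $m\ge4$.
\end{lemma}
\begin{proof}
Suppose that $0\ne T\in\cT_m$, and take a connected closed diagram of copies of $T$ with nonzero value. It has at least twice as many edges as vertices, so two of its edges lie outside a spanning tree. Cutting them gives $R\in\cT_4$ with nonzero trace as an operator on $\C^d\otimes\C^d$. The powers of $R$ lie in $\cT_4$ by Lemma~\ref{lem:diagrams}. The projection $P$ onto the generalized eigenspace of a nonzero eigenvalue is a polynomial in $R$ without constant term. So $0\ne P\in\cT_4$ and $P^2=P$. We use the following claim, whose proof comes after this one.

\begin{claim}\label{claim:diagonal}
There are a basis $e_1,\dots,e_d$ of $\C^d$ with $e_i^{\tp}e_j=\mathbf 1[i=j]$, and an integer $r\ge1$, such that $P=\sum_{i=1}^re_i^{\otimes4}$.
\end{claim}

Let $G$ be an arbitrary graph. Introduce two consecutive arguments $v,v'$ for each vertex $v$, and let
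\[
\Phi=\prod_{v\in V(G)}\exp\Big(\sum_j\theta_{v,j}\theta_{v',j}\Big)\prod_{uv\in E(G)}\exp\big(V_P(\theta_u,\theta_{u'},\theta_v,\theta_{v'})\big).
\]
The factors in the first product are copies of $K_1$. By Lemma~\ref{lem:operations}, we can construct in polynomial time a planar gadget for $\Phi$ over a fixed finite subset of $\cC$. The function $\prod_j\sigma_j\sigma_j'=\lim_{w\to\infty}w^{-d}K_w$ also belongs to $\cC$. Attach it to each pair $v,v'$, and sum over all arguments. The value of this planar instance is $q^{2|V(G)|}$ times the coefficient in $\Phi$ of the top monomial $\prod_{v,j}\theta_{v,j}\theta_{v',j}$.

To evaluate this coefficient, put $\eta_{a,i}=\sum_j(e_i)_j\theta_{a,j}$ and $y_{v,i}=\eta_{v,i}\eta_{v',i}$. The $y_{v,i}$ commute and have square zero. We have $\sum_j\theta_{v,j}\theta_{v',j}=\sum_iy_{v,i}$, and taking $d$-th powers shows that the top monomial is $\prod_{v,i}y_{v,i}$. By Claim~\ref{claim:diagonal},
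\[
\Phi=\prod_{i=1}^d\prod_{v}(1+y_{v,i})\ \prod_{i=1}^r\prod_{uv\in E(G)}(1+y_{u,i}\,y_{v,i}).
\]
The coefficient of the top monomial is therefore the $r$-th power of the number of matchings of $G$. By Theorem~\ref{thm:hard}(c), this contradicts tameness.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:diagonal}]
By Lemma~\ref{lem:symmetric}, $P$ is a symmetric tensor. Its range $\mathcal R$ is spanned by the symmetric matrices $P^{ij}=(P_{ijkl})_{k,l}$. The tensor
\[
(P^{ij}P^{i'j'})_{kl}=\sum_nP_{ijkn}P_{nli'j'}
\]
belongs to $\cT_6$, so it too is symmetric. Symmetry in $k,l$ shows that $P^{ij}$ and $P^{i'j'}$ commute. Symmetry in $j,l$ shows that their product is $\sum_nP_{nji'j'}P^{in}\in\mathcal R$. Thus $\mathcal R$ is a commutative algebra of symmetric matrices.

Since $P$ is idempotent and self-adjoint for the standard bilinear form, the form $\operatorname{tr}(XX')$ is nondegenerate on $\mathcal R$. A nilpotent $X\in\mathcal R$ has $\operatorname{tr}(XX')=0$ for all $X'\in\mathcal R$, and so is zero. The nilpotent part of a matrix is a polynomial in that matrix without constant term. Hence every member of $\mathcal R$ is diagonalizable.

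The joint eigenspaces of $\mathcal R$ are mutually orthogonal for the bilinear form on $\C^d$. So they are nondegenerate and have orthonormal bases. In the resulting basis of $\C^d$, $P_{ijkl}=0$ unless $k=l$, and therefore unless $i=j=k=l$. Finally, $P^2=P$ gives $P_{iiii}\in\{0,1\}$.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $\cC$ be a maximal tame set containing a positive, positive definite matrix. Then the domain can be identified with $\{\pm1\}^d$ so that every $f\in\cC$ is a matchgate product.
\end{theorem}
\begin{proof}
Use the coordinates of Theorem~\ref{thm:cube}. We may assume that $d\ge1$ and $f\ne0$. We treat three cases of increasing generality.

First, let $f$ be even with constant term $1$. By Lemmas~\ref{lem:logarithms}, \ref{lem:diagrams}(b) and~\ref{lem:noquartic}, $\log f$ is homogeneous of degree two. Being even, it equals $\sum_j\sum_{a<b}A^{(j)}_{ab}\theta_{a,j}\theta_{b,j}$ for some skew-symmetric matrices $A^{(j)}$. So
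\[
f=\bigotimes_{j=1}^d\ \sum_{S\subseteq[k]}\operatorname{Pf}\big(A^{(j)}_S\big)\,\theta_S ,
\]
which is a matchgate product by Theorem~\ref{thm:matchgates}(c).

Second, let $f$ have nonzero constant term, which we scale to $1$. We show that $f$ is even. We have $f_0\in\cC$ by Lemma~\ref{lem:operations}, and $f_0^{-1}\in\cC$ by Lemma~\ref{lem:logarithms}. So $g=ff_0^{-1}\in\cC$, and $g_0=1$. Scale one generator of $g$ by $c$ and set the others to zero. Corollary~\ref{cor:firstorder} then shows that $g$ has no term of degree one. Consequently
\[
(g\otimes g)_0=1+\sum_{\epsilon\ne0}g_\epsilon\otimes g_\epsilon\ \in\cC
\]
has no term of degree two. By the first case it is the exponential of its part of degree two, and so it equals $1$. Thus $g_\epsilon=0$ for all $\epsilon\ne0$, and $f=f_0$.

Third, let $f$ be arbitrary. The even function $\Phi=(f\otimes f)_0=\sum_\epsilon f_\epsilon\otimes f_\epsilon$ is nonzero. By Lemmas~\ref{lem:nonvanishing}(b) and~\ref{lem:operations}, $f$ occurs in some planar instance over $\cC$ with nonzero value. Deleting one occurrence leaves a gadget, whose function $h\in\cC$ satisfies
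\[
\sum_{x_1,\dots,x_k}f(x_1,\dots,x_k)\,h(x_k,\dots,x_1)\ne0 .
\]
Put $\Delta=\sum_{a=1}^k\Delta_{a,\,2k+1-a}$. The pairs in $\Delta$ are nested, so they introduce no signs, and the sum above is $q^k$ times the constant term of $\exp(\Delta)(f\otimes h)$. By the second case, that function is a matchgate product. Applying $\exp(-\Delta)$ shows that $f\otimes h$ is one too, by the remark after Lemma~\ref{lem:operations}.

Finally, choose a Fourier character with nonzero coefficient in $h$. Multiply $f\otimes h$ pointwise by it, and sum over the arguments of $h$. In each layer this is a gadget over $\hM$, and the result is a nonzero multiple of $f$. So $f$ is a matchgate product.
\end{proof}

\section{Dichotomy for Complex Weights}

\begin{definition}
The \emph{slices} of $f$ at position $a$ are the $q$ vectors obtained by fixing its $a$-th argument. We say that $f$ is \emph{connected at $a$} if these slices are nonzero and cannot be split into two nonempty families that are orthogonal to each other under the Hermitian inner product. A matrix is \emph{separating} if it is connected at position $1$ and no two of its rows are proportional.
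\end{definition}

Every nonsingular positive matrix is separating. More generally, so is every nonsingular complex matrix $A$ for which $A\overline A^{\tp}$ is irreducible.

\begin{theorem}\label{thm:complex}
Let $\cF$ be a finite set of complex valued functions on $D$, and suppose that some gadget over $\cF$ realizes a separating matrix. Then $\PlCSP(\cF)$ is \#P-hard, unless $D$ can be identified with $\{\pm1\}^d$ so that every $f\in\cF$ is a matchgate product. In that case it is computable in polynomial time.
\end{theorem}
\begin{proof}
Tractability is Lemma~\ref{lem:tractable}. Suppose that the problem is not \#P-hard, and let $\cC\supseteq\cF$ be a maximal tame set. It contains a separating matrix $A$. By Corollary~\ref{cor:powers} it also contains $G=A\overline A^{\tp}$ and $Q=G\circ\overline G$.

The matrix $Q$ is nonnegative and positive semidefinite, with positive diagonal and connected support. So $Q^q$ is positive. By the strict Cauchy--Schwarz inequality, all $2\times2$ principal minors of $Q$ are positive. The same holds for the positive semidefinite matrix $Q^q$, which has the same kernel.

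Rescale $Q^q$ on both sides by the inverse square root of its diagonal. The resulting member of $\cC$ has unit diagonal, and its other entries lie in $(0,1)$. A high entrywise power of it is diagonally dominant, and hence positive definite. Now apply Theorem~\ref{thm:structure}.
\end{proof}

\begin{corollary}
Let $M$ be a separating complex matrix, not necessarily symmetric. Then $\PlGH(M)$, on planar directed multigraphs, is \#P-hard unless a simultaneous permutation of rows and columns turns $M$ into a scalar times a tensor product of matrices of the forms $\left(\begin{smallmatrix}a&b\\ b&a\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}a&b\\ -b&-a\end{smallmatrix}\right)$. In that case it is computable in polynomial time.
\end{corollary}

\section{Dichotomy for Positive Weights}

We now drop the assumption that gadgets separate the colors. In this section $\cC$ is an arbitrary maximal tame set, and $\cU$ is the set of its positive unary functions. The counting step in the next lemma parallels the treatment of vertex weights in \cite{LM}.

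\begin{lemma}\label{lem:quotient}
The colors can be named by pairs $(\sigma,z)\in\{\pm1\}^d\times Y$ so that the following hold.
\begin{enumerate}
\item[(a)] In every positive matrix of $\cC$, rows with the same $\sigma$ are proportional.
\item[(b)] The matrix $\mathbf 1[\sigma=\sigma']$ belongs to $\cC$.
\item[(c)] For $f\in\cC$, the function $f^\downarrow$ on $\{\pm1\}^d$ obtained by summing over all the $z$-coordinates is a matchgate product.
\item[(d)] Every $u\in\cU$ depends only on $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x\approx y$ if rows $x$ and $y$ are proportional in every positive matrix of $\cC$. For a positive $A\in\cC$, the matrix of cosines between the rows of $A$ is a rescaling of $AA^{\tp}$, and so lies in $\cC$. An entrywise product of finitely many such matrices gives a positive symmetric $P\in\cC$ that depends only on the $\approx$-classes, equals $1$ on equivalent pairs, and is smaller on other pairs. Its entrywise powers tend to $E=\mathbf 1[x\approx y]$, so $E\in\cC$. The row sums of $E$ are the class sizes. So their reciprocals define some $u_0\in\cU$.

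Consider the functions on $D/{\approx}$ whose lifts to $D$ belong to $\cC$. They form a tame set, because an instance on $D/{\approx}$ is simulated on $D$ by attaching $u_0$ to every variable. This set contains the entrywise powers of the matrix induced by $P$, and high powers are positive definite. It also contains the function $f^\downarrow$ obtained from any $f\in\cC$ by summing over classes, since its lift results from applying $E$ to every argument. Extend it to a maximal tame set, and apply Theorem~\ref{thm:structure}. This names the classes by $\{\pm1\}^d$ and proves (a), (b) and (c).

By (c), each $u\in\cU$ has the same sum over every class. Each color $x$ defines a character $u\mapsto u(x)$ of the monoid $\cU$ under pointwise multiplication, and distinct characters are linearly independent. So each character is defined by equally many colors in every class. We may therefore name the colors within the classes by one set $Y$, in such a way that (d) holds.
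\end{proof}

Let $f\in\cC$ be nonnegative, with all slices nonzero. Summing out all arguments except the $a$-th gives a member of $\cU$, and hence a function of $z$. Normalize it to a probability vector $p_a$ on $Y$, the \emph{profile} of $f$ at $a$. Define
\[
f^{(a)}=p_a(z_a)\sum_{z_a\in Y}f,\qquad f^*=f^\downarrow(\sigma_1,\dots,\sigma_k)\prod_{a=1}^kp_a(z_a).
\]
By Lemma~\ref{lem:quotient}(b), $f^{(a)}\in\cC$. It has the same profiles and the same $f^\downarrow$ as $f$. Applying this operation at all $k$ positions gives $f^*$, which has the form \eqref{eq:layered}.

If the slices at $a$ with the same $\sigma$ are proportional, their ratios are those of $p_a$, and so $f=f^{(a)}$. In particular, Lemma~\ref{lem:quotient}(a) gives
\begin{equation}\label{eq:binary}
A=A^{(1)}=A^{(2)}=A^*\qquad\text{for every positive matrix }A\in\cC .
\end{equation}

\begin{theorem}\label{thm:connected}
Let $\cF$ be a finite set of nonnegative functions on $D$, each connected at every position. Suppose that the mirror image of each $f\in\cF$ is realized by a gadget over $\cF$. Then $\PlCSP(\cF)$ is \#P-hard unless $\cF$ is layered, in which case it is computable in polynomial time.
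\end{theorem}
\begin{proof}
Suppose that the problem is not \#P-hard, and let $\cC\supseteq\cF$ be a maximal tame set. Glue $f\in\cF$ to its mirror image along all arguments except the $a$-th. This planar gadget realizes the Gram matrix $G$ of the slices at $a$. By connectivity, $G^q$ is positive.

If $x$ and $y$ have the same $\sigma$, then rows $x$ and $y$ of $G^q$ are proportional. So the kernel of $G^q$, which is the kernel of $G$, contains a nonzero vector supported on $\{x,y\}$. This says that slices $x$ and $y$ are proportional. Hence $f=f^{(a)}$ for every $a$, and $f=f^*$. Tractability is Lemma~\ref{lem:tractable}.
\end{proof}

\begin{remark}
Positive functions are connected at every position. So are nonnegative functions with nonzero slices that have a safe color, meaning that changing any argument to it never turns a positive value into zero. The hypothesis on mirror images holds for symmetric functions and for functions of arity at most two. It also holds whenever constraints may read their arguments in either direction.
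\end{remark}

Without mirror images, the Gram matrix is not available. We will show that in this case the difference between $f$ and $f^*$ cannot affect any planar instance.

\begin{lemma}\label{lem:ternary}
Let $T\in\cC$ be positive and ternary. Then the unary functions $\phi_1(x)=\sum_vT(x,v,v)$ and $\phi_2(x)=\sum_{v,v'}T(x,v,v')$ are proportional.
\end{lemma}
\begin{proof}
For $w\in\cU$, put $T_w(v,v')=\sum_xw(x)T(x,v,v')$. Let $p$ and $p'$ be the profiles of $T$ at positions $2$ and $3$. Applying \eqref{eq:binary} to $\sum_{v'}T$ and to $\sum_vT$ shows that $p$ and $p'$ are also the profiles of $T_w$. So by \eqref{eq:binary} again,
\[
T_w\big((\sigma,z),(\sigma',z')\big)=p(z)\,p'(z')\,B_w(\sigma,\sigma').
\]
Here $B_w=T_w^\downarrow$ is a positive matchgate product, and hence symmetric.

Two copies of $T$, without any reflection, realize $G(x,\tilde x)=\sum_{v,v'}T(x,v,v')\,T(\tilde x,v',v)$. For $w,\tilde w\in\cU$ we get
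\[
\sum_{x,\tilde x}w(x)\,G(x,\tilde x)\,\tilde w(\tilde x)=\langle p,p'\rangle^2\,\langle B_w,B_{\tilde w}\rangle .
\]
Since $G=G^*$, and since $w$ and $\tilde w$ depend only on $z$, the left side is a function of $w$ times a function of $\tilde w$. So the Gram matrix of the $B_w$ has rank one. Therefore $T_w=c(w)T_1$ for some scalars $c(w)$, where $1$ is the constant function.

It follows that $\langle w,\phi_i\rangle=c(w)\langle1,\phi_i\rangle$ for $i=1,2$. So $\phi_1/\langle1,\phi_1\rangle-\phi_2/\langle1,\phi_2\rangle$ is orthogonal to all of $\cU$. But $\phi_1,\phi_2\in\cU$, and so this difference is zero.
\end{proof}

\begin{lemma}\label{lem:replace}
In a planar instance whose constraints are positive members of $\cC$, replacing one occurrence of $f$ by $f^{(a)}$ does not change the partition function.
\end{lemma}
\begin{proof}
To \emph{detach} an edge of this constraint means to remove its end from its variable, and join it to a new variable of degree one. Detach edge $a$, and call the new variable $x$ and the old one $x'$. They lie on a common face, so the instance becomes a gadget for a positive matrix $A(x,x')\in\cC$. The original partition function is $\operatorname{tr}A$.

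Now detach the other edges of the constraint one at a time, in cyclic order. At each step, the edges already detached lie in a face that borders the next edge. So after the step, $x$ lies on a common face with the new and the old variable of that edge. These three variables are the arguments of a positive ternary gadget $T$. The unary function induced at $x$ is $\sum_vT(x,v,v)$ before the step, and $\sum_{v,v'}T(x,v,v')$ after it. By Lemma~\ref{lem:ternary}, its profile does not change.

At the end the constraint is disconnected from the rest of the instance, and the profile at $x$ is $p_a$. So $p_a$ is also the profile of $A$ at its first position. Replacing $f$ by $f^{(a)}$ therefore replaces $A$ by $A^{(1)}$, which equals $A$ by \eqref{eq:binary}.
\end{proof}

\begin{theorem}\label{thm:positive}
Let $D$ be any finite domain, and let $\cF$ be any finite set of positive functions on $D$. Then $\PlCSP(\cF)$ is \#P-hard, unless there is a layered set $\{f^*:f\in\cF\}$ such that replacing every $f$ by $f^*$ preserves the partition function of every planar instance. In that case $\PlCSP(\cF)$ is computable in polynomial time by the FKT algorithm.
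\end{theorem}
\begin{proof}
If the problem is not \#P-hard, extend $\cF$ to a maximal tame set and define $f^*$ as above. The functions $f^{(a)}$ are again positive members of $\cC$. So Lemma~\ref{lem:replace}, applied in turn to every position of every constraint, replaces each $f$ by $f^*$. Tractability is Lemma~\ref{lem:tractable}.
\end{proof}

\begin{remark}
For positive algebraic weights this completes a three-way classification. If every $f\in\cF$ is a product of unary functions, then $\CSP(\cF)$ is computable in polynomial time on all instances. Otherwise some Gram matrix of slices is positive and has rank at least two. A possibly nonplanar gadget realizes it, so $\CSP(\cF)$ is \#P-hard by \cite{BG}. Theorem~\ref{thm:positive} says that such a problem either remains \#P-hard on planar instances, or is solved there by a holographic reduction to the FKT algorithm.
\end{remark}

\begin{remark}
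One cannot require $f^*=f$ in Theorem~\ref{thm:positive}. Let $D=\{1,2,3,4\}\times\{\pm1\}$ and $e_a(i,s)=s\,\mathbf 1[i=a]$, and put
\[
f(x_1,x_2,x_3,x_4)=1+\tfrac12\,e_1(x_1)e_2(x_2)e_3(x_3)e_4(x_4).
\]
Expand $Z$ according to the set $S$ of constraints that contribute their second term. A term vanishes unless, at each variable, the edges from $S$ all have the same position and are even in number. Consider a component of the subgraph formed by the edges from $S$, with $n\ge1$ constraints. It has $4n$ edges and at most $2n$ variables. Along a face the position advances by one at each constraint, so every face has length at least $8$, and there are at most $n$ faces. This contradicts Euler's formula. So on planar instances $f$ can be replaced by the constant $1$.

On the other hand, the Gram matrix of the slices of $f$ at position $1$ is $512+2e_1(x)e_1(y)$. It is positive, with constant row sums and a nonconstant diagonal, which is impossible for the Gram matrix of a function of the form \eqref{eq:layered}. So $f$ is not layered. By Theorem~\ref{thm:connected}, adding the mirror image of $f$ turns this trivial planar problem into a \#P-hard one.
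\end{remark}

\begin{thebibliography}{99}

\bibitem{Bra} S.~Bravyi. Contraction of matchgate tensor networks on non-planar graphs. \emph{Contemp. Math.} 482, 2009.

\bibitem{Bul} A.~Bulatov. The complexity of the counting constraint satisfaction problem. \emph{J. ACM} 60, 2013.

\bibitem{BG} A.~Bulatov and M.~Grohe. The complexity of partition functions. \emph{Theoret. Comput. Sci.} 348, 2005.

\bibitem{CC} J.-Y.~Cai and X.~Chen. Complexity of counting CSP with complex weights. \emph{J. ACM} 64, 2017.

\bibitem{CCL} J.-Y.~Cai, X.~Chen and P.~Lu. Graph homomorphisms with complex values: a dichotomy theorem. \emph{SIAM J. Comput.} 42, 2013.

\bibitem{CF} J.-Y.~Cai and Z.~Fu. Holographic algorithm with matchgates is universal for planar \#CSP over Boolean domain. arXiv:1603.07046.

\bibitem{CG} J.-Y.~Cai and A.~Gorenstein. Matchgates revisited. \emph{Theory Comput.} 10, 2014.

\bibitem{CLX} J.-Y.~Cai, P.~Lu and M.~Xia. Holographic algorithms with matchgates capture precisely tractable planar \#CSP. \emph{SIAM J. Comput.} 46, 2017.

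\bibitem{CM23} J.-Y.~Cai and A.~Maran. The complexity of counting planar graph homomorphisms of domain size 3. \emph{STOC}, 2023.

\bibitem{CM24} J.-Y.~Cai and A.~Maran. Polynomial and analytic methods for classifying complexity of planar graph homomorphisms. arXiv preprint, December 2024.

\bibitem{CMY} J.-Y.~Cai, A.~Maran and B.~Young. Planar graph homomorphisms: a dichotomy and a barrier from quantum groups. arXiv:2601.23198.

\bibitem{CT} J.-Y.~Cai and Z.~Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828.

\bibitem{DG} M.~Dyer and C.~Greenhill. The complexity of counting graph homomorphisms. \emph{Random Structures Algorithms} 17, 2000.

\bibitem{DR} M.~Dyer and D.~Richerby. An effective dichotomy for the counting constraint satisfaction problem. \emph{SIAM J. Comput.} 42, 2013.

\bibitem{GGJT} L.~A.~Goldberg, M.~Grohe, M.~Jerrum and M.~Thurley. A complexity dichotomy for partition functions with mixed signs. \emph{SIAM J. Comput.} 39, 2010.

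\bibitem{GoWa} R.~Goodman and N.~Wallach. \emph{Symmetry, Representations, and Invariants}. Springer, 2009.

\bibitem{GW} H.~Guo and T.~Williams. The complexity of planar Boolean \#CSP with complex weights. \emph{J. Comput. System Sci.} 107, 2020.

\bibitem{HJKSY} M.~Hebenstreit, R.~Jozsa, B.~Kraus, S.~Strelchuk and M.~Yoganathan. All pure fermionic non-Gaussian states are magic states for matchgate computations. arXiv:1905.08584.

\bibitem{Kas} P.~W.~Kasteleyn. Graph theory and crystal physics. In \emph{Graph Theory and Theoretical Physics}, Academic Press, 1967.

\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem{LM} C.~Liu and B.~Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412.

\bibitem{MCT} A.~Maran, J.-Y.~Cai and Z.~Tang. Spectral methods for the complexity of planar graph homomorphisms. arXiv:2609.36072.

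\bibitem{Mul} H.~M.~Mulder. Interval-regular graphs. \emph{Discrete Math.} 41, 1982.

\bibitem{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan. \emph{Geometric Invariant Theory}. Third edition, Springer, 1994.

\bibitem{Reg} G.~Regts. Edge-reflection positivity and weighted graph homomorphisms. arXiv:1302.6497.

\bibitem{TF} H.~N.~V.~Temperley and M.~E.~Fisher. Dimer problem in statistical mechanics---an exact result. \emph{Philos. Mag.} 6, 1961.

\bibitem{Val79} L.~G.~Valiant. The complexity of enumeration and reliability problems. \emph{SIAM J. Comput.} 8, 1979.

\bibitem{Val08} L.~G.~Valiant. Holographic algorithms. \emph{SIAM J. Comput.} 37, 2008.

\bibitem{Ver} D.~Vertigan. The computational complexity of Tutte invariants for planar graphs. \emph{SIAM J. Comput.} 35, 2005.

\end{thebibliography}

\end{document}
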